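\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}

\title[Elliptic curves with $\Z/2\Z\times\Z/6\Z$-torsion]{The distribution of $2$-Selmer groups of elliptic curves with $\Z/2\Z\times\Z/6\Z$-torsion}
\author{Claude}
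\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2018, Chan--Hanselman--Li \cite{CHL} tabulated the ranks and $2$-Selmer ranks of the elliptic curves over $\Q$ with torsion $\Z/2\Z\times\Z/8\Z$. We determine the limit of the Selmer statistics in the neighbouring family, with torsion $\Z/2\Z\times\Z/6\Z$. When these curves are ordered by height, the $2$-Selmer group modulo torsion follows the Poonen--Rains distribution. The $2$-Selmer group has average size $12$, and at least $20.9\%$ of the curves have rank $0$. We obtain the same law for a class of non-isotrivial elliptic surfaces whose singular fibres lie over rational points. These results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}
Let $E/\Q$ be an elliptic curve whose points of order $2$ are all rational. Its rank is at most $\dim\Sel_2(E)-2$. The model of Poonen and Rains \cite{PR} suggests that, in a family with no further structure, this bound equals $j$ with probability
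\[\alpha_j:=\prod_{i\ge0}(1+2^{-i})^{-1}\prod_{i=1}^{j}\frac{2}{2^i-1}.\]
The first values are $\alpha_0=0.2097\ldots$, $\alpha_1=0.4194\ldots$ and $\alpha_2=0.2796\ldots$.

In \cite{CHL}, the authors collected data on ranks, root numbers and $2$-Selmer groups for the torsion group $\Z/2\Z\times\Z/8\Z$, in order to test such predictions in a thin family. For quadratic twists of a fixed curve, the distribution is known in wide generality by work of Heath-Brown \cite{HB1,HB2}, Swinnerton-Dyer \cite{SD}, Kane \cite{Kane} and Smith \cite{Smith}. The geometry of numbers gives the average size of small Selmer groups in large families \cite{BS,BH}.

Less is known for a one-parameter family with varying $j$-invariant. Cho and Jeong \cite{CJ} bounded the average analytic rank in each torsion family under GRH. Koymans and Smith \cite{KS}, extending work of Koymans, Pagano and Sofos \cite{KPS}, found the order of magnitude of the moments of $|\Sel_2|$ when the Galois module $E[2]$ is constant. Their sieve discards the largest bad primes, so it does not give a distribution. A positive proportion of the fibres of a non-isotrivial surface are expected to have the generic rank \cite{CP}, and Zywina \cite{Zywina} gave a surface with infinitely many such fibres.

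In this paper we study the curves with torsion $\Z/2\Z\times\Z/6\Z$. By \cite{Ono}, they are the nonsingular curves
\begin{equation}\label{eq:26}
y^2=x\big(x+a^3(a+2b)\big)\big(x+b^3(2a+b)\big)
\end{equation}
with $a,b$ coprime integers. We call this the $(2,6)$-torsion family. The \emph{parameter height} of a curve is the least value of $\max\{|a|,|b|\}$ among its models \eqref{eq:26}. Our results hold for this height and for the naive height.

\subsection*{Main Results}
We determine the whole distribution of the $2$-Selmer rank.

\newtheorem*{thmA}{Theorem~\ref{thm:26}}
\begin{thmA}
For every $j\ge0$, the curves with $\dim\Sel_2(E)=j+2$ have density $\alpha_j$ in the $(2,6)$-torsion family.
\end{thmA}

Together with the moment bounds of \cite{KS}, this gives the following.

\newtheorem*{thmB}{Theorem~\ref{thm:average}}
\begin{thmB}
In the $(2,6)$-torsion family, the average size of $\Sel_2(E)$ is $12$, the upper limit of the average rank is less than $1.265$, and at least $20.9\%$ of the curves have rank $0$.
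\end{thmB}

A recent preprint \cite{OA} proves the converse to the theorem of Gross--Zagier and Kolyvagin at the prime $2$. Granting it, at least $41.9\%$ of the curves have rank $1$, and at least $62.9\%$ satisfy the rank part of the Birch and Swinnerton-Dyer conjecture. Nothing else in this paper depends on \cite{OA}.

Theorem~\ref{thm:26} is a case of Theorem~\ref{thm:main}, which treats semistable families with full $2$-torsion whose discriminant is a product of linear forms, under two mild conditions. We do not reach the family of \cite{CHL} itself, whose discriminant has three irreducible quadratic factors. Nor do we prove that the average rank is $1/2$.

The Selmer group is governed by the Legendre symbols between the prime factors of the linear forms, of which there are six in \eqref{eq:26}. Higher order Fourier analysis controls the symbols that involve a small prime. We do not estimate the symbols between two large primes at all. Instead we use the fact that each of them depends on only \emph{two} of the forms. We arrange the curves in large finite clusters, in which the same pairs of forms recur many times. The uncontrolled symbols of a cluster then carry far less than one bit of information per curve. For any fixed values of these symbols, the Selmer ranks in the cluster are independent and have the predicted law. A union bound finishes the proof.

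\subsection*{Outline of the paper}
Section~\ref{sec:prelim} introduces the families and carries out the $2$-descent. Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:symbols} treats the symbols that involve a small prime. The clusters are constructed, and the theorems proved, in Section~\ref{sec:proofs}.

\section{Some preliminary properties of the families}\label{sec:prelim}

\subsection{The parametrization}\label{sec:par}
Let $A_1,A_2,A_3\in\Z[a,b]$ be forms of the same positive even degree, pairwise coprime over $\Q$, with $A_1+A_2+A_3=0$. For a primitive vector $v=(a,b)$ with $A_1A_2A_3(v)\neq0$, put
\[E_v:\ y^2=(x-e_1)(x-e_2)(x-e_3),\qquad e_1=A_2(v),\quad e_2=-A_1(v),\quad e_3=0.\]
Then $e_{\tau+1}-e_\tau=A_{\tau+2}(v)$, with indices modulo $3$. Suppose that
\[A_1A_2A_3=c\,L_1^{m_1}\cdots L_h^{m_h}\]
with pairwise non-proportional primitive linear forms $L_i$. The \emph{type} $\tau(i)$ is defined by $L_i\mid A_{\tau(i)}$. We say that $i$ and $j$ are \emph{linked} if their types differ. Let $h_\tau$ be the number of forms of type $\tau$. Let $t_i\in\Z^2$ be a primitive zero of $L_i$, and put $u_i=A_{\tau(i)+2}(t_i)$. We call the family \emph{balanced} if
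\begin{itemize}
\item for each $i$, either $m_i$ is odd or $u_i$ is a square, and
\item $h_\tau<h/2$ for each $\tau$.
\end{itemize}
We assume this from now on. One example is $A_\tau=(k_{\tau+1}^2-k_{\tau+2}^2)(a^2-k_\tau^2b^2)$, for any distinct positive integers $k_1,k_2,k_3$.

Some Selmer elements may come from the generic fibre. Consider the triples
\begin{equation}\label{eq:triple}
f=(f_1,f_2,f_3),\qquad f_\tau=c_\tau\prod_{\tau(j)\ne\tau}L_j^{\epsilon_j},
\end{equation}
with $\epsilon_j\in\{0,1\}$, $c_\tau\in\Q^\times/\Q^{\times2}$ and $c_1c_2c_3=1$. Let $\cK$ be the group of those for which every $f_\tau$ has even degree and every $f_{\tau(i)}(t_i)u_i^{\epsilon_i}$ is a square. It is finite, because the $\epsilon_j$ determine the $c_\tau$. We identify $H^1(\Q,E_v[2])$ with the group of triples of square classes with product $1$, so that a point maps to $(x-e_\tau)_\tau$. Put $\cK_v=\{f(v):f\in\cK\}$ and
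\[s(v):=\dim\Sel_2(E_v)-\dim\big(\Sel_2(E_v)\cap\cK_v\big).\]

\begin{proposition}\label{prop:26}
The $(2,6)$-torsion family is balanced, and for this family $s(v)=\dim\Sel_2(E_v)-2$.
\end{proposition}
\begin{proof}
Put $(a_1,a_2,a_3)=(a,b,-a-b)$ and $b_\tau=a_{\tau+1}-a_{\tau+2}$. Then \eqref{eq:26} is the family with $A_\tau=a_\tau^3b_\tau$, which is balanced.

Let $f\in\cK$, with exponents $\epsilon_\tau$ at $a_\tau$ and $\epsilon_\tau'$ at $b_\tau$. The degree condition says that $\delta=\epsilon_\tau+\epsilon'_\tau\bmod2$ is independent of $\tau$. At $(a_1,a_2,a_3)=(0,1,-1)$ we have $b_2=b_3=-1$ and $u=1$. At $(-2,1,1)$ we have $b_2=3$, $b_3=-3$ and $u=-3$. Hence, modulo squares,
\[c_1=(-1)^{\epsilon_2'+\delta}=3^{\epsilon_2'}(-3)^{\epsilon_1'+\epsilon_3'}.\]
It follows that $\epsilon_1'+\epsilon_2'+\epsilon_3'=0$ and $\delta=0$. By cyclic symmetry $c_\tau=(-1)^{\epsilon'_{\tau+1}}$. The four resulting triples are the images of the $2$-torsion points. They stay distinct at $v$, since $E_v(\Q)$ has no point of order $4$.
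\end{proof}

\subsection{Local conditions}
We write Jacobi symbols $[\cdot/\cdot]$ and Hilbert symbols additively, with values in $\F_2$. Let $S_0$ consist of $\infty$, $2$, and the primes dividing $c$, some $u_i$, or some $\det(L_i,L_j)$ with $i\ne j$. A prime $p\notin S_0$ is \emph{simple} if it divides some $L_i(v)$ exactly once. It then has type $\tau=\tau(i)$. A local class $x$ at such a prime is \emph{admissible} if $\ord_px_\tau$ is even. For admissible $x$ put
\[\xi_p(x)=\ord_p x_{\tau+1}\bmod 2,\qquad \zeta_p(x)=[x_\tau/p]+[u_i/p]\,\xi_p(x).\]

The Kummer image at $p$ consists of the admissible classes with $\zeta_p=0$. Indeed, a point with nonsingular reduction has $x_\tau=1$ and $\xi_p=0$. A point reducing to the node has $x_\tau=u_i$, and if $u_i$ is not a square modulo $p$ then $\xi_p=m_i\equiv1$. Both groups have order $4$, so they agree.

If $v\equiv\mu t_i\bmod p$ and the constants in \eqref{eq:triple} are prime to $p$, then
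\begin{equation}\label{eq:zetaf}
\zeta_p(f(v))=(\deg f_\tau)\,[\mu/p]+[f_\tau(t_i)u_i^{\epsilon_i}/p].
\end{equation}
In particular, $\cK_v$ satisfies the local condition at every simple prime.

At any place, let $Q_p(x)=(-A_2A_3x_1,-A_1A_3x_2)_p$ be the invariant of the conic $\sum_\tau A_\tau(v)x_\tau z_\tau^2=0$. It vanishes on the Kummer image, since $\sum A_\tau=\sum A_\tau e_\tau=0$. It is a quadratic form whose bilinear form is the local Tate pairing, as in \cite{PR}. At a simple prime we have
\begin{equation}\label{eq:Q}
Q_p(x)=\zeta_p(x)\,(\xi_p(x)+m_i)\qquad\text{for admissible }x.
\end{equation}
To see this, note that if $\xi_p+m_i$ is even, then the three coefficients of the conic have valuations of equal parity, so it has a point. Otherwise it has a point exactly when $x_\tau$ is a square, and in this case $[u_i/p]\xi_p=0$ because the family is balanced.

\subsection{The Selmer group as a radical}\label{sec:descent}
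Let $z_0$ exceed the primes in $S_0$. Let $R_i$ be the product of the primes above $z_0$ dividing $L_i(v)$. Suppose that these primes are simple and that each $R_i>1$. \emph{Mark} one prime factor of each $R_i$, and let $\cF$ be the set of unmarked ones. Let $T$ consist of $S_0$ and the primes up to $z_0$ dividing some $L_i(v)$. Let $\Sel^0$ be the group of Selmer elements of the form $f(v)$, with $f$ as in \eqref{eq:triple} and the $c_\tau$ supported on $T$.

Define an alternating matrix $M$ on $\cF$ as follows. For two primes of different types, both entries are $[p/p']$, for one chosen order of the pair. The other entries are $0$.

\begin{lemma}\label{lem:descent}
There are a subspace $V\subset\F_2^{\cF}$ of codimension $O(|T|)$ and an alternating form $B$ on $V$ such that $\Sel_2(E_v)/\Sel^0$ is isomorphic to the radical of $B+M$ on $V$. The pair $(V,B)$ is determined by:
\begin{enumerate}
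\item[(a)] the set $T$, the Kummer images at its places, and the square classes at these places of the $R_i$ and of the $p\in\cF$, where at a simple $t\in T$ only the $R_i$ and $p$ of type different from that of $t$ are needed;
\item[(b)] the symbols $[R_j/R_i]$ and $[R_j/p]$, for $i,j$ linked and $p\in\cF$ dividing $R_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $n^{(\tau)}$ for the triple with $1$ in position $\tau$ and $n$ elsewhere. Let $\cH$ be the group of classes
\[x=x^0\prod_i\big(R_i^{(\tau(i))}\big)^{\epsilon_i}\prod_{p\in\cF}\big(p^{(\tau(p))}\big)^{\eta_p},\qquad x^0\text{ supported on }T,\]
that satisfy the local conditions at $T$ and have $\sum_{p\mid R_i}\zeta_p(x)=0$ for each $i$. Inside $\cH$, the Selmer group is cut out by $\zeta:=(\zeta_p)_{p\in\cF}=0$, and $\Sel^0$ by $\eta=\zeta=0$. Put $V=\eta(\cH)$. Its codimension is $O(|T|)$.

Let $R=\prod R_i$ have $\omega$ prime factors. By Poitou--Tate duality, the global classes satisfying the local conditions away from $R$ have Lagrangian image in $\bigoplus_{p\mid R}H^1(\Q_p,E_v[2])$. In this space, let $J$ be the subspace of admissible families with $\sum_{p\mid R_i}\zeta_p=0$ for each $i$. On $J$ put $\eta_p=\xi_p+\xi_P$, where $P$ is the marked prime of the same $R_i$. Then \eqref{eq:Q} gives $\sum_{p\mid R}Q_p=\zeta\cdot\eta$ on $J$. The kernel of the surjection $(\eta,\zeta):J\to\F_2^{\cF}\oplus\F_2^{\cF}$ is orthogonal to $J$, and its dimension $\omega+h$ is the codimension of $J$. So this kernel is $J^\perp$, and the image $\overline{\cH}$ of $\cH$ in $J/J^\perp$ is again Lagrangian. By Hilbert reciprocity, $\zeta\cdot\eta$ vanishes on $\overline{\cH}$.

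It follows that $(0,\zeta)\in\overline{\cH}$ if and only if $\zeta\perp V$. Therefore $\zeta(x)\cdot\eta(x')$ is a well defined alternating form on $V$, with radical $\eta(\Sel_2(E_v))$. Call it $B+M$. For $p\mid R_i$ of type $\tau$, we have
\[\zeta_p(x)=[x^0_\tau/p]+[u_i/p]\xi_p(x)+\sum_{\tau(j)\ne\tau}\epsilon_j[R_j/p]+\sum_{\tau(p')\ne\tau}\eta_{p'}[p'/p].\]
No simple prime of type $\tau$ occurs in $x_\tau^0$. By quadratic reciprocity, the data (a) and (b) therefore determine both $\zeta-M\eta$ and the conditions defining $\cH$.
\end{proof}

\section{Background}\label{sec:background}

\subsection{Moments, parity and Tamagawa ratios}
For either parity, the numbers $2\alpha_j$ with $j$ of that parity form a probability distribution, and by \cite{HB2,PR} its moments are
\begin{equation}\label{eq:moments}
\sum_j2\alpha_j\prod_{0\le i<k}(2^j-2^i)=2^{k(k+1)/2}.
\end{equation}
By Monsky \cite{Monsky} and the Cassels--Tate pairing, the root number of $E_v$ equals $(-1)^{\dim\Sel_2(E_v)}$. The \emph{Tamagawa ratio} of a $2$-isogeny $E\to E'$ is, up to a bounded factor, $\prod_pc_p(E')/c_p(E)$.

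\begin{theorem}[Koymans--Smith, \cite{KS}, Theorem 1.3]\label{thm:KS}
For $\kappa\ge0$, the mean of $|\Sel_2(E_v)|^\kappa$ over $|v|\le N$ is $O((\log N)^{\beta})$. Here $\beta$ is the largest of $0$ and the exponents of $\log N$ in the $\kappa$-th moments of the three Tamagawa ratios.
\end{theorem}

\subsection{Gowers norms}
Let $k\ge2$ and $d\le Y$. For a real function $f$ supported on an interval of length $O(Y)$, put
\[\|f\|_{k,d}^{2^k}=\frac{d^k}{Y^{k+1}}\sum_{x\in\Z}\ \sum_{\mathbf h\in(d\Z)^k}\ \prod_{\omega\in\{0,1\}^k}f(x+\omega\cdot\mathbf h).\]
Up to constants, $\|f\|_{k,1}$ is the usual norm $\|f\|_{U^k}$, and $\|f\|_{k,d}^{2^k}$ is the mean of $\|f(b+d\,\cdot)\|_{U^k}^{2^k}$ over $b\bmod d$. By Fourier expansion, restricting $f$ to an interval multiplies these norms by $O(\log Y)$ at most.

For fixed pairwise non-proportional linear forms $\ell$, bounded functions $f_\ell$ and a convex set $\Omega\subset[-Y,Y]^2$, the generalized von Neumann inequality \cite[Appendix C]{GT} gives
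\begin{equation}\label{eq:vN}
\sum_{w\in\Omega\cap\Z^2}\prod_\ell f_\ell(\ell(w))\ll Y^2\min_\ell\|f_\ell\|_{U^k}^{c},
\end{equation}
where $k$ and $c\in(0,1]$ depend only on the forms. We also need two deep results. They were used together, for a different purpose, by Green and Sawhney \cite{GS}.

\begin{theorem}[Leng, \cite{Leng}, Section 5]\label{thm:Leng}
Let $P$ be the product of the primes below $\exp((\log Y)^{1/10})$, and let $\Lambda_Y(x)=\frac{P}{\varphi(P)}\1_{(x,P)=1}$. For all $k$ and $A$, the von Mangoldt function satisfies $\|(\Lambda-\Lambda_Y)\1_{[1,Y]}\|_{U^k}\ll_{k,A}(\log Y)^{-A}$.
\end{theorem}

For a finite set $I\subset\Z$, put
\[\square_I(f)=\frac1Y\sum_x\E_{\mathbf h^0,\mathbf h^1\in I^k}\prod_{\omega\in\{0,1\}^k} f(x+h_1^{\omega_1}+\dots+h_k^{\omega_k}).\]

\begin{theorem}[Kravitz--Kuca--Leng, \cite{KKL}, a case of Theorem 1.10]\label{thm:KKL}
For each $k$ there are $k'$ and $c>0$ such that, if $|f|\le1$ and $H=\lceil\sqrt Y\rceil$, then
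\[\E_{1\le e\le H}\ \square_{e\cdot\{-H,\dots,H\}}(f)\ll(\|f\|_{U^{k'}}+1/Y)^c.\]
\end{theorem}

\begin{lemma}\label{lem:concat}
With the same $k'$ and $c\le1$, every $f$ with $|f|\le1$ satisfies
\[\sum_{d'\le\sqrt{Y/d}}\frac1{d'}\|f\|_{k,dd'}^{2^k}\ll(\log Y)^2(\|f\|_{k',d}+d/Y)^c.\]
\end{lemma}
\begin{proof}
By averaging over the classes modulo $d$, we may take $d=1$. Let $I\subset d'\Z$ consist of integers of size $O(Y)$. For $F$ supported on an interval of length $O(Y)$, Cauchy--Schwarz gives
\[\frac{d'}Y\sum_{b\bmod d'}\Big(\sum_{x\equiv b}F(x)\Big)^2\ll\sum_x\big(\E_{e\in I}F(x+e)\big)^2.\]
Using this in each of the $k$ directions, we get $\|f\|_{k,d'}^{2^k}\ll\square_I(f)$. Take $I=e\cdot\{-H,\dots,H\}$ and average over the multiples $e\le H$ of $d'$. In the sum over $d'$, each $e$ then has weight $O(1/H)$ times its number of divisors. Now apply Cauchy--Schwarz and Theorem~\ref{thm:KKL}.
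\end{proof}

\section{Legendre symbols along linear forms}\label{sec:symbols}

\subsection{The statement}
Fix a large integer $n$, a set of at most $n$ pairwise non-proportional primitive linear forms $\ell$ on $\Z^2$, and a convex polygon $\mathcal R$ in whose interior none of them vanishes. Let $w$ be uniformly random in $X\mathcal R\cap\Z^2$, with $X\to\infty$. In this section implied constants may depend on the fixed data. A quantity is \emph{acceptable} if it is at most $C/n+o(1)$ with $C$ absolute. It is \emph{negligible} if it is $O_A((\log X)^{-A})$ for every $A$. Put
\begin{gather*}
r=\log\log X,\qquad W=(\lfloor\log r\rfloor!)^2,\qquad K=\lceil10\log_2n\rceil,\\
z_0=\exp(r^3),\qquad z_1=X^{1/n^4},\qquad z_2=X^{1/n^2}.
\end{gather*}
Note that $W\le\log X$. A \emph{prime of $\ell$} is a prime $p\nmid W$ dividing $\ell(w)$. It is \emph{tiny}, \emph{small}, \emph{medium} or \emph{big} according as it lies in $(1,z_0]$, $(z_0,z_1]$, $(z_1,z_2]$ or $(z_2,\infty)$. Medium and big primes are \emph{large}. Let $q_1$ and $q$ be the products of the primes of all the forms up to $z_1$ and up to $z_2$. We call $w$ \emph{typical} if:
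\begin{enumerate}
\item[(T1)] $8\rad(W)\gcd(W,\ell(w))$ divides $W$ for each $\ell$, and $p^2\nmid\prod_\ell\ell(w)$ for every prime $p\nmid W$;
\item[(T2)] $q_1\le z_2^{1/10}$ and $q\le X^{1/10}$;
\item[(T3)] each form has at most $(\log r)^2$ tiny primes, $r+O(r^{2/3})$ small primes, at most $K$ large primes, and at least one big prime.
\end{enumerate}

The probability of failure is acceptable. For (T1) it is $o(1)$. For (T2) we apply Markov's inequality to $\log q_1$ and $\log q$. The counts of tiny and small primes follow from the inequalities of Markov and Tur\'an, and (T1) and (T2) force a big prime once $|\ell(w)|>X^{1/2}$. Finally, if $\ell$ has more than $K$ large primes, then $\ell(w)$ has at least $2^K$ squarefree divisors of size $O(X/z_1)$ composed of them. The mean number of such divisors is at most $(1+o(1))\prod_{z_1<p\le X}(1+1/p)\le2n^4$.

For each form, list its small, medium and big primes, each in uniformly random order. Mark the last big prime. Put $d_\ell=Wq_1/\gcd(Wq_1,\ell(w))$. The \emph{row} of a big prime of $\ell$ is its square class in $(\Z/d_\ell\Z)^\times$. We pad the list of unmarked big primes to length $K$ with \emph{dummy} primes, whose rows are independent and uniform. Below, primes above $z_0$ are referred to only by their positions in the lists. Let $\cU$ record:
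\begin{itemize}
\item the tiny primes, the class of $w$ modulo $W$ and modulo each tiny prime, and the numbers of small and of medium primes of each form;
\item for each unmarked prime above $z_0$, dummy or not, its square classes modulo $W$ and modulo the tiny primes of the other forms;
\item the symbols $[\ell'(w)/p]$, for $p$ a small or medium prime of $\ell$ and $\ell'\ne\ell$.
\end{itemize}
Let $\cM$ record one symbol $[p/p']$ for each pair of unmarked primes above $z_0$, dummy or not, that belong to different forms and of which at least one is small.

\begin{proposition}\label{prop:symbols}
The law of $(\cU,\cM)$ is within an acceptable total variation distance of a law under which, given $\cU$, the entries of $\cM$ are independent and uniform.
\end{proposition}

Smith \cite{Smith} proved a statement of this kind for the prime factors of a single integer. Here it is essential that the exponents in $z_1$ and $z_2$ are only polynomially small in $n$, so that $K\ll\log n$.

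\subsection{Twisted products of primes}
Let $\pi$ be the indicator function of the primes above $z_2$.

\begin{lemma}\label{lem:twisted}
Fix $k,\kappa\ge2$, and let $X^{1/2}\le Y\le X^2$. For real characters $\chi_1,\dots,\chi_{\kappa-1}$ modulo $d$, not all principal, let $f_\chi$ be the restriction to $[1,Y]$ of the Dirichlet convolution $(\chi_1\pi)*\dots*(\chi_{\kappa-1}\pi)*\pi$. Then
\[\sum_{d\le z_2^{1/9}}\frac1d\max_\chi\|f_\chi\|_{k,d}\]
is negligible, uniformly in $Y$.
\end{lemma}
\begin{proof}
For $f$ supported on integers of size $\asymp Y'$, define the seminorm
\[\|f\|_d^*=\sup\frac{d^k}{Y'^{k+1}}\Big|\sum_x\sum_{\mathbf h\in(d\Z)^k}f(x)\prod_{\omega\ne0}F_\omega(x+\omega\cdot\mathbf h)\Big|,\]
over real functions $|F_\omega|\le1$ supported on intervals of length $Y'$. It has three properties.
\begin{enumerate}
\item[(i)] We have $\|f\|_d^*\ll\min(\|f\|_1/Y',\|f\|_{k,d})$. If $f$ is bounded, then also $\|f\|_{k,d}^{2^k}\ll\|f\|^*_d$.
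\item[(ii)] We have $\|\chi f\|_d^*\le\|f\|_d^*$ for a real character $\chi$ modulo $d$.
\item[(iii)] If $\gamma$ is supported on integers of one order of magnitude, then $\|\gamma*f\|_d^*\ll\|f\|_d^*\sum_m|\gamma(m)|/m$.
\end{enumerate}
The first uses the Gowers--Cauchy--Schwarz inequality. The second holds because $\chi(x)=\chi(x+h_1)$. For the third, write $x=mx'$ and $\mathbf h=\mathbf h^0+m\mathbf h'$, with $\mathbf h'\in(d\Z)^k$ and $m^k$ choices of $\mathbf h^0$.

Restrict each prime in $f_\chi$ to a dyadic range, and remove the cutoff at $Y$ from the pieces that meet $[1,Y]$. This costs a power of $\log X$. By (i), (iii) and partial summation, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{d\le z_2^{1/9}}\frac1d\max_{\chi\ne\chi_0}\big\|(\chi\Lambda\1_I)*(\Lambda\1_J)\big\|_d^*
\end{equation}
is negligible, uniformly for subintervals $I,J$ of dyadic intervals in $[z_2,X^3]$.

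The idea is to split a short prime factor off the first variable and attach it to the second. Let $Z=z_2^{\varepsilon}$, with $\varepsilon>0$ small in terms of $k$. Let $\Delta=(\log X)^{-B}$, with $B$ large. Let $\beta$ be the multiple of the indicator of the primes in $(Z,(1+\Delta)Z]$ for which $\sum\beta(p)/p=1$. For a real function $|\psi|\le1$, put $\theta_\psi=\sum\psi(p)\beta(p)/p$. We claim that for any subinterval $I'$ of a dyadic interval in $[z_2^{1/2},X^3]$,
\begin{equation}\label{eq:transfer}
\big\|(\psi\beta)*(\Lambda\1_{I'})-\theta_\psi\Lambda\1_{ZI'}\big\|_d^*\ll\Delta\log X+\mathcal E(d),
\end{equation}
where $\mathcal E(d)$ does not depend on $\psi$ and $\sum_{d\le z_2^{1/9}}\mathcal E(d)/d$ is negligible.

By Theorem~\ref{thm:Leng}, Lemma~\ref{lem:concat}, (i) and (iii), we may replace the two copies of $\Lambda$ by their models $\Lambda'$ and $\Lambda''$ at the two scales. The first term becomes $\Lambda'(x)\sum_{p\mid x}\psi(p)\beta(p)\1_{pI'}(x)$. By (i), changing $pI'$ to $ZI'$ costs $O(\Delta\log X)$, and omitting the $O(1)$ primes $p\mid d$ has negligible cost. We are left with
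\[f(x)=\1_{ZI'}(x)\sum_{p\nmid d}\psi(p)\beta(p)\Big(\Lambda'(x)\1_{p\mid x}-\frac{\Lambda''(x)}p\Big).\]
Expand $\|f\|_{k,d}^{2^k}$ as a sum over tuples $(p_\omega)$. In a fixed class of $x$ modulo $d$, the variables range over a box of side at least $z_2^{1/3}$, while $\prod p_\omega$ is a small power of $z_2$. A prime $p$ that occurs more than once contributes a density $O(p^{-2})$, since two vertices of the cube are independent modulo $p$. So such tuples contribute $Z^{-1}(\log X)^{O(1)}$ in total.

If the $p_\omega$ are distinct, multiply out the $2^k$ brackets. By the fundamental lemma of the sieve, each term is $\pm(\mathfrak S+\text{negligible})/\prod p_\omega$, where $\mathfrak S$ is a volume times a product of local densities. We can use the same $\mathfrak S$ for every term. Indeed, a prime $p$ sieved by only one of $\Lambda',\Lambda''$ has local factor $1+O(p^{-2})$ if $p\nmid d$, and $1+O(1/p)$ if $p\mid d$. The signs cancel, and \eqref{eq:transfer} follows.

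Use \eqref{eq:transfer} with $\psi=1$ and $I'=I/Z$, followed by (ii) and (iii). This replaces the function in \eqref{eq:goal} by
\[(\chi\Lambda\1_{I/Z})*(\chi\beta)*(\Lambda\1_J).\]
Now use it with $\psi=\chi$ and $I'=J$. We find that the seminorm in \eqref{eq:goal} is $\ll|\theta_\chi|+\Delta\log X+\mathcal E(d)$, with a new $\mathcal E$ of the same kind.

It remains to see that $\sum_d\max_{\chi\neq\chi_0}|\theta_\chi|/d$ is negligible. Passing to primitive characters changes $\theta_\chi$ negligibly. Apply the large sieve to $\theta_\chi^j$, with $j$ fixed and $Z^j\ge X^2$. It shows that only $(\log X)^{O_{A,B}(1)}$ primitive characters of conductor at most $X$ have $|\theta_\chi|>(\log X)^{-A}$. By Siegel--Walfisz, the nontrivial ones have conductor larger than any fixed power of $\log X$. So the multiples of these conductors contribute negligibly. As $A$ and $B$ are arbitrary, the lemma follows.
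\end{proof}

\subsection{Proof of Proposition~\ref{prop:symbols}}
Let $\sigma$ record $q$ and the class of $w$ modulo $Wq$.

\emph{Step 1: the independent model.} In this model, $w\bmod W$ and the $w\bmod p$, for $p\le z_2$ not dividing $W$, are independent and uniform. Fix $\sigma$ with $q\le X^{1/10}$, and sieve its residue class by the remaining primes up to $z_2$. The sieve has dimension $n$, and we use the level $X^{1/10}=z_2^{n^2/10}$. As all sieving primes exceed $\log r$, the constant in the dimension condition is $1+o(1)$. By the fundamental lemma \cite[Theorem 6.9]{FI}, the probability of $\sigma$ is its model probability times $1+O(e^{9n-n^2/10})+o(1)$, with an absolute constant. So the two laws of $\sigma$ are at an acceptable distance.

\emph{Step 2: the rows.} We show that for typical $w$, given $\sigma$ and the numbers $\kappa_\ell$ of big primes, the rows of the unmarked big primes are independent and uniform, up to a negligible error. After padding, the rows are then uniform given $\sigma$ alone.

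Put $m_\ell=\gcd(Wq,\ell(w))$. Choose real characters $\chi_{\ell,j}$ modulo $d_\ell$ for $1\le j<\kappa_\ell$, not all principal. By (T3) there are $(\log X)^{O(1)}$ choices. Let $f_\ell=(\chi_{\ell,1}\pi)*\dots*(\chi_{\ell,\kappa_\ell-1}\pi)*\pi$. By Fourier inversion, it suffices to show that
\begin{equation}\label{eq:rows}
\frac1{X^2}\sum_\sigma\sum_\chi\Big|\sum_{w}\prod_\ell f_\ell\big(|\ell(w)|/m_\ell\big)\Big|
\end{equation}
is negligible. Here $\sigma$ is typical, and $w\in X\mathcal R$ runs over its class modulo $Wq$. Indeed, apart from the $O(X^2/z_2)$ vectors with a repeated big prime, the product is supported on the typical $w$ with the given $\sigma$ and $\kappa_\ell$. On these it is $\prod\kappa_\ell!$ times the mean of the character over the orderings.

Take $\ell$ with a nonprincipal character, and write $Wq=mdd'$ with $m=m_\ell$ and $d=d_\ell$. The argument of $f_\ell$ lies in a class $b\bmod dd'$ in $[1,Y]$, where $Y\asymp X/m$. By \eqref{eq:vN}, the inner sum is $\ll(X/Wq)^2\|f_\chi(b+dd'\,\cdot)\|_{U^k}^c$. Given $m,d,d',b$, there are at most $W^2n^{\omega(q)}m$ possible $\sigma$. This is because there are at most $p$ choices for $w$ modulo a prime $p$ of $\ell$, and at most $n$ modulo a prime of another form. So the contribution of $\ell$ to \eqref{eq:rows} is at most
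\[(\log X)^{O(1)}\sum_{m\le X^{1/9}}\frac1m\sum_{d\le z_2^{1/9}}\frac1d\max_\chi\sum_{d'\le X^{1/10}}\frac1{d'}\|f_\chi\|_{k,dd'}^c.\]
This is negligible by H\"older's inequality and Lemmas~\ref{lem:concat} and~\ref{lem:twisted}.

\emph{Step 3: the remaining symbols.} Work in the independent model, and condition on typical values of the data in the first item of $\cU$. The pairs $(p,w\bmod p)$ in the lists of small and medium primes are then independent, apart from being distinct, and each $p$ has probability $O(1/p)$. Dropping distinctness costs $O(r^2/z_0)$. Each remaining bit of $\cU$ about these primes depends on a single pair.

Fix the values of these bits, and a nonempty set of entries of $\cM$ between these primes. In the corresponding Fourier coefficient, fix all the primes except the two in one chosen entry. What remains is
\[\sum_{z_0<p,p'\le z_2}\frac{a_pb_{p'}}{pp'}\Big(\frac p{p'}\Big)\ll z_0^{-1/32}(\log X)^2\qquad(a_p,b_{p'}\ll1),\]
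by \cite[Lemma 4]{HB1}. There are $\exp(O(r^2))$ coefficients, and $z_0=\exp(r^3)$. Hence these entries are uniform given the bits, up to an error $o(1)$. With Steps 1 and 2 and quadratic reciprocity, this proves the proposition. \qed

\section{Proofs}\label{sec:proofs}

\subsection{Overlapping random matrices have independent coranks}
Let $\cG$ be a finite set of $h$-tuples $g=(\ell_1^g,\dots,\ell_h^g)$ of labels, such that no label occurs in two different positions. Let the following data depend on a parameter $r\to\infty$.

Each label $\ell$ has index sets $S_\ell\subset I_\ell$, both of size $r+o(r)$. We call the indices in the $S_\ell$ \emph{small}. Let $M$ be a random alternating matrix on $\bigsqcup I_\ell$. Its entries at the pairs of indices with different labels, at least one of them small, are independent and uniform. Its other entries are $0$. For $g\in\cG$, let $V_g\subset\bigoplus_i\F_2^{I_{\ell_i^g}}$ have codimension $o(r)$, and let $B_g$ be a non-random alternating form on $V_g$. Let $M_g$ be the form given by the blocks of $M$ that join linked positions of $g$. Let $s_g$ be the corank of $B_g+M_g$ on $V_g$.

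\begin{lemma}\label{lem:matrix}
The $s_g$ are asymptotically independent. If $j\equiv\dim V_g\bmod2$, then $s_g=j$ with probability $2\alpha_j+o(1)$.
\end{lemma}
\begin{proof}
We use the method of moments, as in \cite{HB2}. Fix spaces $F_g=\F_2^{k_g}$, and put $F=\bigoplus F_g$ and $k=\dim F$. We compute the expected number of families of injections of the $F_g$ into the radicals.

A family of injections $F_g\to V_g$ gives a linear map $x:F\to\bigoplus_\ell\F_2^{I_\ell}$. Let $x_i$ be its component on the labels in position $i$. Let $K_i$ be the kernel of $x_i$ followed by the projection to the small indices. For a label $\ell$, put $F(\ell)=\bigoplus_{g\ni\ell}F_g$, and let
\[J_i=\bigoplus_{\ell\text{ in position }i}\Big(F(\ell)\cap\bigcap_{j\text{ linked to }i}\ker x_j\Big).\]
Fix all the subspaces $K_i$ and $J_i$. There are at most $2^{r\sum(k-\dim K_i)+o(r)}$ families with these subspaces.

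Consider one of them. If it lands in the radicals, then the vectors $M_gx(e)$, for $e$ in a basis of each $F_g$, have only $2^{o(r)}$ possible values. Choose a bounded set $Z$ of indices on which $\sum_jx_j(F)$ projects injectively. Let $\ell$ be in position $i$ and $p\in S_\ell\setminus Z$. The $p$-th coordinates of our vectors impose $\dim F(\ell)-\dim(J_i\cap F(\ell))$ independent conditions on the entries of $M$ in $\{p\}\times Z$. These sets of entries are disjoint, and each affects only its own conditions. So the probability is at most $2^{-r\sum(k-\dim J_i)+o(r)}$. The total contribution is at most
\[2^{r\sum_i(\dim J_i-\dim K_i)+o(r)}.\]

For linked $i,j$ we have $J_i\subset K_j$. If their types are $\tau,\tau'$ and the third type is $\tau''$, put $\theta_{ij}=(h_\tau+h_{\tau'}-h_{\tau''})/(2h_\tau h_{\tau'})$. This is positive because the family is balanced, and all row and column sums are $1$. Hence
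\[\sum_i(\dim K_i-\dim J_i)=\sum_{i,j\text{ linked}}\theta_{ij}(\dim K_j-\dim J_i).\]
So the contribution is $o(1)$ unless $J_i=K_j$ for all linked $i,j$. The graph of linked positions is connected and contains a triangle, so in that case all the $J_i$ and $K_i$ are one subspace. It is stable under the projections to the $F(\ell)$. As the tuples are distinct, it is stable under the projections to the $F_g$. But $x$ vanishes on it and is injective on each $F_g$. Hence it is zero.

We may therefore assume that every $K_i$ is zero. This holds for $(1-o(1))\prod|V_g|^{k_g}$ families. Let $e$ run through the bases of the $F_g$. The linear relations among the conditions on $M$ are the families $y(e)\in V_{g(e)}$ for which $\sum_eM_{g(e)}(x(e),y(e))$ vanishes identically. This means that
\[\sum_ex_i(e)\otimes y_j(e)=\sum_ey_i(e)\otimes x_j(e)\qquad(i,j\text{ linked})\]
at every pair of indices of which at least one is small. On the small indices, the $x_i(e)$ are linearly independent. So there $y_i=C_ix_i$ for $k\times k$ matrices $C_i$, with $C_j=C_i^{\mathsf T}$ for linked $i,j$. It follows that all the $C_i$ equal one symmetric matrix $C$. The pairs with just one small index then give $y=Cx$ at all indices. Since $y(e)$ is supported on the labels of $g(e)$, the matrix $C$ is block diagonal.

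Conversely, every symmetric block diagonal $C$ gives a relation. The prescribed values satisfy this relation, because the $B_g$ are alternating. The probability is thus exactly $\prod_g2^{k_g(k_g+1)/2}|V_g|^{-k_g}$, and we obtain
\[\E\prod_g\prod_{0\le i<k_g}(2^{s_g}-2^i)\longrightarrow\prod_g2^{k_g(k_g+1)/2}.\]

Pass to a subsequence on which the parities of the $\dim V_g$ are fixed and the joint law converges. The limit has the moments of the product law, by \eqref{eq:moments}. For $s\equiv j\bmod 2$ we have
\[\1_{s=j}=\prod_{\substack{i\ge0,\ i\ne j\\ i\equiv j\bmod2}}\frac{1-2^{s-i}}{1-2^{j-i}}.\]
The coefficient of $2^{ks}$ on the right is $O_j(2^{k-k^2})$, and the $k$-th moment of $2^s$ is $O(2^{k(k+1)/2})$. So products of these series may be integrated term by term, and the moments determine the limit.
\end{proof}

\subsection{Both parities are equally likely}
From now on, $\cB\subset[-1,1]^2$ is a convex polygon and $\cC\subset\Z^2$ is a periodic set. Sums over $v$ run over primitive vectors with $E_v$ nonsingular.

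\begin{lemma}\label{lem:parity}
We have $\sum_{v\in\cC\cap N\cB}(-1)^{s(v)}=o(N^2)$.
\end{lemma}
\begin{proof}
Fix a large $P$. Outside a set of vectors of upper density $O(1/P)$, no prime above $P$ divides $\prod L_i(v)$ twice, and each $L_i(v)$ has a prime factor above $P$. Then $\cK\to\cK_v$ is injective, and by \eqref{eq:zetaf} the group $\cK_v$ satisfies the local conditions above $P$. The local root number at a simple $p\mid L_i(v)$ is $-(\frac{u_i}p)$. The local conditions and root numbers at the places up to $P$, including $\infty$, are locally constant in $v$. So is the product of the $(\frac{u_i}{p})$, by quadratic reciprocity.

After removing a further set of arbitrarily small density, we can therefore divide $\cC\cap N\cB$ into finitely many congruence classes and polygons, on each of which
\[(-1)^{s(v)}=\pm\prod_i\lambda(|L_i(v)|).\]
Here $\lambda$ is the Liouville function. The sum of this product over a congruence class in a dilated polygon is $o(N^2)$, by \cite[Proposition 9.1]{GT} together with \cite{GT2,GTZ}. Now let $P\to\infty$.
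\end{proof}

\subsection{The Selmer rank follows the Poonen--Rains distribution}

\begin{theorem}\label{thm:main}
For every balanced family, all $\cB$ and $\cC$, and every $j\ge0$,
\[\sum_{v\in\cC\cap N\cB}\big(\1_{s(v)=j}-\alpha_j\big)=o(N^2).\]
\end{theorem}

We give the applications first. If the generic rank is $\rho$ and $|\cK|=2^{\rho+2}$, then a proportion at least $\alpha_0$ of the fibres have rank exactly $\rho$, by Silverman's specialization theorem.

In the $(2,6)$-torsion family, all but finitely many curves arise from exactly twelve vectors $v$. These are obtained by permuting $(a_1,a_2,a_3)$ and changing the sign. After a division into congruence classes, a bound on either height confines $v$ to a dilate of a bounded region, which can be approximated by polygons. So Theorem~\ref{thm:main} and Proposition~\ref{prop:26} give the following.

\begin{theorem}\label{thm:26}
For every $j\ge0$, the curves with $\dim\Sel_2(E)=j+2$ have density $\alpha_j$ in the $(2,6)$-torsion family.
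\end{theorem}

\begin{theorem}\label{thm:average}
In the $(2,6)$-torsion family, the average size of $\Sel_2(E)$ is $12$, the upper limit of the average rank is less than $1.265$, and at least $20.9\%$ of the curves have rank $0$.
\end{theorem}
\begin{proof}
Consider the isogeny with kernel generated by $(e_\tau,0)$. At a simple prime of type $\tau$, the ratio $c_p(E')/c_p(E)$ is $2$ if the reduction is split and $1$ otherwise. The reduction is split at all such primes dividing $a_\tau$, and at those dividing $b_\tau$ with $p\equiv1\bmod3$. At the simple primes of the other four forms the ratio is $1/2$. So the exponent of the $\kappa$-th moment of the Tamagawa ratio is
\[\tfrac32(2^\kappa-1)+4(2^{-\kappa}-1).\]
This is negative when $2^\kappa=5/2$. By Theorem~\ref{thm:KS}, $|\Sel_2(E)|$ has a bounded moment of order $\kappa>1$, so it is uniformly integrable. Its average is therefore $4\sum2^j\alpha_j=12$, and the average of $\dim\Sel_2(E)-2$ is $\sum j\alpha_j<1.265$. The last assertion holds because $\alpha_0>0.209$.
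\end{proof}

If $\dim\Sel_2(E)-2$ is $0$ or $1$, then it equals the $2^\infty$-Selmer corank, by the Cassels--Tate pairing. The theorem of \cite{OA} states that, for a curve with a rational point of order $2$, a corank of $0$ or $1$ equals both the rank and the analytic rank. This gives the other two percentages in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Phi(v)=\1_{s(v)=j}-2\alpha_j\1_{s(v)\equiv j\bmod2}$. By Lemma~\ref{lem:parity}, it suffices to show that the sum of $\Phi$ is $o(N^2)$. In the estimates involving $y$ below, implied constants depend only on the family.

\emph{Step 1: good lattices.} Let $y$ be large. Let $\Pi$ be the product of the primes in $(y,y^2]$, and let $\nu$ be its number of divisors. Call a sublattice of $\Z^2$ of index $m\mid\Pi$ \emph{good} if
\begin{itemize}
\item it has a basis with entries at most $y\sqrt m$ in absolute value, and
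\item for each $i$, at least ten primes dividing $m$ divide all its values of $L_i$.
\end{itemize}
A vector $v$ that is primitive modulo $\Pi$ lies in exactly one lattice of index $m$, namely $\Z v+m\Z^2$.

Choose such a $v\bmod\Pi$ and a divisor $m$ uniformly at random. As $y\to\infty$, the numbers of primes dividing $\gcd(m,L_i(v))$ become independent Poisson variables of mean $\frac12\log2$. A nonzero vector $x$ lies in the lattice with probability at most $\gcd(x,m)/m$. So the lattice has a nonzero vector shorter than $2\sqrt m/y$ with probability $O(y^{-2})$, and otherwise a reduced basis satisfies the first condition. Hence the lattice is good with probability at least $3c_0$, for some $c_0>0$ independent of $y$.

Let $\mathcal E_y$ be the set of such $v$ that lie in at least $c_0\nu$ good lattices. It is periodic modulo $\Pi$ and has density at least $c_0$. We shall prove that
\begin{equation}\label{eq:main}
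\limsup_{N\to\infty}\frac1{N^2}\Big|\sum_{v\in\cC\cap N\cB}\Phi(v)\Big|\ll\frac1y\qquad\text{for every periodic }\cC\subset\mathcal E_y.
\end{equation}
This suffices. Indeed, take $y_1,\dots,y_k$ with $y_{i+1}=y_i^2$. The sets $\mathcal E_{y_i}$ are independent. Divide an arbitrary $\cC$ according to the first of them that contains $v$. The upper limit for $\cC$ is then $O(1/y_1+(1-c_0)^k)$, which is as small as we please.

\emph{Step 2: clusters.} For each good lattice, choose one matrix $g$ whose columns are a basis as above. For $D$ a power of $2$, let $\cG_D$ be the set of those $g$ of index in $[D,2D)$. There are $O(y^2)$ values of $D$, and $|\cG_D|\ll\nu D$. For $v$ in the sum \eqref{eq:main}, let $c(v)\le1/c_0$ be $\nu$ divided by the number of good lattices containing $v$. Put $c(v)=0$ for all other $v$. Then
\[\sum_{v\in\cC\cap N\cB}\Phi(v)=\frac1\nu\sum_D\sum_{w\in\Z^2}\ \sum_{g\in\cG_D}c(gw)\Phi(gw).\]
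For a given $D$, only $w\in[-X,X]^2$ contribute, where $X=2yN/\sqrt D$. So \eqref{eq:main} follows if we show, for each $D$, that
\begin{equation}\label{eq:cluster}
\limsup_{X\to\infty}\ \E_w\Big|\sum_{g\in\cG_D}c(gw)\Phi(gw)\Big|\ll\nu Dy^{-5}.
\end{equation}

Let $\ell_i^g$ be the primitive form proportional to $L_i\circ g$, with a fixed convention for the sign. The tuple $(\ell_i^g)_i$ determines $g$ up to a scalar, since $h\ge3$. As the index is squarefree, it determines $g$. The number of forms is less than $n:=\lceil\exp(y^3)\rceil$. We use Section~\ref{sec:symbols} with this $n$, so that $K\ll y^3$.

The key point is that few \emph{pairs} of forms occur:
\begin{equation}\label{eq:pairs}
\#\{(\ell_i^g,\ell_{i'}^g):g\in\cG_D,\ i\ne i'\}\ll\nu Dy^{-18}.
\end{equation}
Indeed, $L_i\circ g$ has content at least $y^{10}$, so the coefficients of $\ell_i^g$ are at most $R\ll y^{-9}\sqrt D$. The determinant of a pair divides $\det(L_i,L_{i'})\Pi$, so it has $O(\nu)$ possible values. Given the determinant and the first form $\ell$, there are $O(R/|\ell|)$ choices for the second. Summing over $\ell$ gives $O(\nu R^2)$ pairs.

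We make two further reductions. Colour each form independently and uniformly with one of $1,\dots,h$, and keep $g$ if $\ell_i^g$ has colour $i$ for every $i$. Each $g$ is kept with probability $h^{-h}$. So it is enough to prove \eqref{eq:cluster} for the set $\cG$ of matrices kept by a given colouring. Next, cut $[-X,X]^2$ along the lines $\ell=0$ and along the sides of the polygons $g^{-1}N\cB$. The pieces are dilates of fixed convex polygons, and we may restrict $w$ to one of them.

\emph{Step 3: descent in a cluster.} For typical $w$ and large $X$, the weights $c(gw)$ depend only on $w\bmod W$. If $c(gw)\ne0$, then Lemma~\ref{lem:descent} applies to $v=gw$, with the threshold $z_0$ and the marked primes of Section~\ref{sec:symbols}. We have $|T|=O((\log r)^2)$, and $R_i$ is the product $R_\ell$ of the primes of $\ell=\ell_i^g$ above $z_0$.

We claim that, outside an event of acceptable probability, $\Sel^0=\Sel_2(E_v)\cap\cK_v$ for all these $g$. The inclusion $\supset$ holds because the constants in $\cK$ are supported on $S_0$. For the other inclusion, work in the independent model and fix $T$. There are $2^{O((\log r)^2)}$ triples \eqref{eq:triple} with constants supported on $T$. If such a triple $f$ is not in $\cK$, then for some $i$ either $f_{\tau(i)}$ has odd degree, or $f_{\tau(i)}(t_i)u_i^{\epsilon_i}$ defines a nonprincipal character $\chi$ of modulus at most $\exp(r^4)$. In the second case,
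\[\sum_{z_0<p\le z_1}\frac{\chi(p)}p\le\log L\Big(1+\frac1{\log z_1},\chi\Big)+O(\log r)\le O(\log r).\]
In both cases, \eqref{eq:zetaf} shows that $f(v)$ satisfies the local conditions at all the small primes of $\ell_i^g$ with probability at most $e^{-r/3}$. Summing over $f$ and $g$ proves the claim.

With probability $1-o(1)$, the class of $w$ modulo $W$ determines the Kummer images at the primes dividing $W$. At each fixed prime this is local constancy, and the primes beyond a large constant are all good or simple with probability close to $1$. So $\cU$ determines the data (a) of Lemma~\ref{lem:descent}. It also determines the symbols $[R_j/p]$ in (b) when $p$ is small or medium.

Let $\cY$ record what is missing. It consists of the number of big primes of each form and, for each pair $(\ell,\ell')$ in \eqref{eq:pairs}, the following symbols:
\begin{itemize}
\item $[p/p']$, for large primes $p$ of $\ell$ and $p'$ of $\ell'$;
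\item $[R_{\ell'}/p]$, for big primes $p$ of $\ell$;
\item $[R_{\ell'}/R_\ell]$.
\end{itemize}
This is $O(K^2)=O(y^6)$ bits for each pair. By \eqref{eq:pairs}, the number of possible values of $\cY$ is at most $\exp(O(\nu Dy^{-12}))$, independently of $X$.

Move the entries between two large primes from $M$ to $B$ in Lemma~\ref{lem:descent}, and extend vectors by zero at the dummy primes. Outside an event of acceptable probability, we then have
\[s(gw)=\text{the corank of }B_g+M_g\text{ on }V_g\qquad(g\in\cG,\ c(gw)\ne0).\]
Here $M_g$ is built from $\cM$ as in Lemma~\ref{lem:matrix}. The pair $(V_g,B_g)$ is a function of $(\cU,\cY)$, and $V_g$ has codimension $o(r)$.

\emph{Step 4: the union bound.} Fix $\cU$, and a value of $\cY$ that can occur with it. The coranks just described define a function $\Sigma_{\cU,\cY}(\cM)$, which equals $\sum_{g\in\cG}c(gw)\Phi(gw)$ when the three arguments take their true values. Suppose that $\cM$ is uniform. By Lemma~\ref{lem:matrix}, in the limit $X\to\infty$ this function is a sum of $O(\nu D)$ independent bounded variables of mean zero. By Hoeffding's inequality, $|\Sigma_{\cU,\cY}(\cM)|>\nu Dy^{-5}$ with probability at most
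\[2\exp(-c_1\nu Dy^{-10})+o(1),\]
where $c_1>0$ depends only on the family. The $o(1)$ is uniform in $\cU$ and $\cY$, since Lemma~\ref{lem:matrix} allows arbitrary sequences of data.

Now sum over the $\exp(O(\nu Dy^{-12}))$ values of $\cY$, and note that $\nu\ge2^y$. For large $y$, the probability that $|\Sigma_{\cU,\cY}(\cM)|>\nu Dy^{-5}$ for \emph{some} $\cY$ is at most $y^{-5}+o(1)$. This event depends only on $(\cU,\cM)$. So by Proposition~\ref{prop:symbols}, its true probability is at most $y^{-5}+C/n+o(1)$. Outside this event and those excluded in Step 3, the sum over $\cG$ is at most $\nu Dy^{-5}$ in absolute value, whatever the true value of $\cY$ may be. It is always $O(\nu D)$, and $1/n\le y^{-5}$. This proves \eqref{eq:cluster}, and with it the theorem.
\end{proof}

\end{document}
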